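\documentclass[oneside, 12pt]{amsart}

\usepackage{amssymb,amsmath,enumerate,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem}{Theorem}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\ida}{\mathfrak{a}}
\newcommand{\idb}{\mathfrak{b}}
\newcommand{\idc}{\mathfrak{c}}
\newcommand{\idi}{\mathfrak{i}}
\newcommand{\idm}{\mathfrak{m}}
\newcommand{\idp}{\mathfrak{p}}
\newcommand{\idq}{\mathfrak{q}}
\newcommand{\idt}{\mathfrak{t}}
\newcommand{\idM}{\mathfrak{M}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Spa}{\operatorname{Spa}}
\newcommand{\prc}{\mathrm{prc}}
\newcommand{\ra}{\rightarrow}

\begin{document}

\title[\'Etale uniformization]{\'Etale uniformization of noetherian schemes}
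\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Gabber's local uniformization of quasi-excellent schemes, including its
prime-to-$\ell$ form, can be achieved by morphisms that are \'etale over any prescribed
regular open set. This holds in all dimensions and characteristics, in particular in mixed
characteristic. It suffices that the complement of the open set is quasi-excellent; the only
obstruction then lies in the formal completions. For example, an arbitrary local noetherian ring
has a uniformization that is \'etale over the punctured spectrum if and only if the punctured
spectrum of its completion is regular.
\end{abstract}

\maketitle
\tableofcontents

%===========================================================
\section*{Introduction}

A basic question about a noetherian scheme $X$ is whether its singularities can be removed while
the regular locus is left alone. Formal completions put a limit on this.
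By a theorem of Krull, a one-dimensional local domain has finite normalization exactly when its
completion is reduced, and Lipman \cite{Lipman 1978} found the corresponding criterion for surfaces.
Schr\"oer \cite{Schroeer 2020} used the $p$-radical closure to produce whole families of
local domains with non-reduced completion, which therefore cannot be resolved.
Grothendieck showed that $X$ is quasi-excellent if all integral schemes finite over $X$ have
resolutions, and asked for the converse (\cite{EGA IVb}, Section 7.9).
The converse holds in characteristic zero, by Hironaka and Temkin \cite{Temkin 2008}, and in dimension
three, by Cossart and Piltant \cite{Cossart; Piltant 2019}.
Very recently, Perry and Schreieder \cite{Perry; Schreieder 2026} sketched a proof of resolution for
varieties in large characteristic. They also mention an anonymous Lean project treating arbitrary positive
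characteristic, which we have not examined. Nothing below depends on these developments.

The main tool available for all quasi-excellent schemes is \emph{Gabber's local uniformization theorem}
\cite{Illusie; Laszlo; Orgogozo 2014}, which builds on de Jong's alterations \cite{de Jong 1996}.
It provides finitely many regular schemes, generically finite over $X$, to which all valuations lift
after a field extension. It gives no control over the regular locus: the morphisms
may ramify there, they may contract subschemes there, and the extensions of function fields may be
inseparable. Separability is known for varieties over perfect fields
(\cite{de Jong 1996}, compare also \cite{Knaf; Kuhlmann 2009}).
Control over a prescribed open set is known in rigid geometry: Hartl \cite{Hartl 2003} proved that a smooth
rigid space over a discretely valued field has semistable models \'etale locally, and
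Temkin \cite{Temkin 2017} and Zavyalov \cite{Zavyalov 2021} extended this to other ground fields.
These three results concern spaces that are smooth over a non-archimedean field.

In this paper we show that \emph{ramification over the regular locus can always be avoided},
and we determine what happens when excellence fails away from the singularities.
Let $\ell$ be either $1$ or a prime number. Call a valuation ring \emph{$\ell$-special} if it is
henselian and every finite separable extension of its field of fractions has degree a power of $\ell$.
For $\ell=1$ this just means that the field of fractions is separably closed.
Given a closed subscheme $Z\subset X$ with complement $U$, an \emph{\'etale uniformization of level $\ell$}
is a morphism of finite type $Y\ra X$ from an affine scheme such that:
\begin{enumerate}[(U1)]
\item $Y$ is regular, and the preimage of $Z$ is the support of a divisor with strict normal crossings;
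\item $Y\ra X$ is \'etale over $U$;
\item if $V$ is $\ell$-special, every morphism $\Spec(V)\ra X$ sending the generic point to $U$ lifts to $Y$.
\end{enumerate}

\begin{maintheorem}
Let $X$ be a noetherian scheme on which $\ell$ is invertible, and $Z\subset X$ a quasi-excellent closed
subscheme with regular complement. Then $(X,Z)$ has an \'etale uniformization of level $\ell$ if and only if
the schemes $\Spec(\hat{\OO}_{X,z})$, $z\in Z$ are regular outside the preimage of $Z$.
This condition holds whenever $X$ is quasi-excellent.
\end{maintheorem}

See Theorem \ref{main}. It follows that valuations on quasi-excellent domains are uniformized by
\emph{separable} extensions, and that every reduced quasi-excellent noetherian scheme has a regular model among the
non-separated algebraic spaces, with unchanged regular locus. We also get a version of Hartl's theorem
that needs neither a ground field nor smoothness. If $Z$ is a closed point, no excellence hypothesis is left, and we
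obtain a criterion in the spirit of Krull and Lipman for isolated singularities of any dimension.

We do not prove Grothendieck's conjecture, because our morphisms $Y\ra X$ are not proper.
Properness cannot be expected short of actual resolution: if $U$ is dense and simply connected, a proper morphism
satisfying (U1)--(U3) contains a resolution of singularities as a connected component.

The proof starts with one of Gabber's regular schemes, embeds it in an affine space over $X$, and moves it.
This has two parts. First, a dilatation produces a thin tube around the embedded scheme, and
the tube is regular although $X$ is not. Inside the tube, equations may be perturbed without creating
singularities. Second, we adjoin $q$-th roots of local coordinates, where $q$ is a very large power
of the residue characteristic. Their derivatives are then negligible, also in mixed characteristic, so a small linear
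perturbation of the equations governs the Jacobian and makes it invertible over $U$.
The first device goes back to N\'eron's smoothening (\cite{Bosch; Luetkebohmert; Raynaud 1990}, Chapter 3) and
to the approximation method of Tougeron and Elkik \cite{Elkik 1973}. The second is a relative of Abhyankar's trick for constructing
\'etale covers of affine spaces, as used by Kedlaya \cite{Kedlaya 2005} and Achinger \cite{Achinger 2017}.

\medskip
Section \ref{preliminaries} collects the known results that we use, together with some standard lemmas.
In Section \ref{uniformizations} we prove that the condition on completions is necessary, and reduce existence
to a statement about one valuation at a time. The main construction occupies Section \ref{construction}.
The theorem and its consequences are deduced in Section \ref{existence}. In Section \ref{local rings} we turn to
local rings, including the intermediate rings of the $p$-radical closure.

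%===========================================================
\section{Monomials, valuation rings and completions}
\label{preliminaries}

Let $C$ be a local noetherian ring. We say that $f\in C$ is a \emph{monomial} if $C$ is regular and
$f=ut_1^{b_1}\cdots t_n^{b_n}$ for a unit $u$ and a regular system of parameters $t_1,\ldots,t_n$.
Since regular local rings are factorial, each divisor of $f$ is then a monomial in the same parameters.
An element $f$ of a noetherian ring $B$ is a monomial in all local rings if and only if $B$ is regular and
the zero set of $f$ is a divisor with strict normal crossings.

\begin{lemma}
\label{open}
Let $B$ be a noetherian ring and $f\in B$. Suppose that $B/fB$ is quasi-excellent and $B[1/f]$ is regular.
Then the set of primes at which $f$ is a monomial is open.
\end{lemma}

\proof
The set contains $\Spec(B[1/f])$. Suppose that $f=ut_1^{b_1}\cdots t_n^{b_n}$ at some prime, where all $b_i>0$ and
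the $t_i$ are part of a regular system of parameters. On a neighborhood, this equation holds with $u$ invertible,
and for each non-empty subfamily of the $t_i$ the higher Koszul homology vanishes and the zero scheme is regular.
For the last property we use that $B/fB$ is quasi-excellent. At each zero of $f$ in this
neighborhood, the $t_i$ that vanish there form a regular sequence with regular quotient. So $f$ is a monomial there.
\qed

\begin{lemma}
\label{descent}
Let $C\ra C'$ be a flat local homomorphism of local noetherian rings, and $e\in\idm_C$ with $C/eC=C'/eC'$.
Then $C$ is regular if and only if $C'$ is, and a regular system of parameters of $C$ is one of $C'$.
Divisibility between elements of $C$ can be tested in $C'$. Moreover, $e$ is a monomial in $C$ if and only if it is one in $C'$.
\end{lemma}

\proof
The two rings have the same completion, and $C\ra C'$ is faithfully flat. This gives all but the last assertion.
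If a parameter $t\in C'$ divides $e$, then the ideal $tC'$ is extended from $C$, so it is generated by an element of $C$.
The last assertion follows.
\qed

\medskip
Recall that for a quasi-excellent ring, the map to the completion along any ideal is regular (\cite{EGA IVb}, 7.8.3).
We also use three deep results.

\begin{theorem}
\label{known}
The following hold.
\begin{enumerate}[\rm (i)]
\item \emph{(Gabber)} If $A$ is noetherian and $A/\ida$ is quasi-excellent, then the $\ida$-adic completion of $A$ is quasi-excellent.
\item \emph{(Temkin)} Let $X$ be a quasi-excellent noetherian $\QQ$-scheme, and $Z\subset X$ a closed subset with regular complement.
Then there is a blowing-up with center supported on $Z$ that satisfies {\rm (U1)}.
\item \emph{(Gabber)} Let $D$ be a quasi-excellent domain in which $\ell$ is invertible, and $0\neq e\in D$.
Let $D\subset V$ be an $\ell$-special valuation ring with perfect field of fractions.
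Then there is a finitely generated $D$-subalgebra $W\subset V$ such that $\Frac(W)$ is finite over $\Frac(D)$, and $e$ is a monomial in all local rings of $W$.
\end{enumerate}
\end{theorem}

Statement (i) is proved in \cite{Kurano; Shimomoto 2021}. Statement (ii) is \cite{Temkin 2008}, Theorem 1.1. To reduce
to integral schemes one first blows up $Z$ and then the intersections of components, and normal crossings become strict
after blowing up strata (\cite{de Jong 1996}, 7.2).

Statement (iii) is the valuative form of \cite{Illusie; Laszlo; Orgogozo 2014}, Expos\'e VII, Th\'eor\`eme 1.1 for $\ell=1$, and
Expos\'e IX, Th\'eor\`eme 1.1 for prime $\ell$. These theorems give a covering of $\Spec(D)$ by generically finite
schemes satisfying (U1). The topology is generated by Nisnevich coverings and by proper surjective generically finite morphisms. For prime $\ell$,
the latter must have a point of degree prime to $\ell$ over each generic point.
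The morphism $\Spec(V)\ra\Spec(D)$ lifts along the former coverings because $V$ is henselian. It lifts along the latter by the valuative
criterion, because all finite extensions of $\Frac(V)$ have degree a power of $\ell$. An affine neighborhood of the center then yields $W$.

\medskip
Let $V$ be a valuation ring and $0\neq e\in\idm_V$. We call $V$ \emph{$e$-complete} if $V=\varprojlim V/e^nV$.
Then $K=V[1/e]$ is the field of fractions. The localization of $V$ at $\sqrt{eV}$ has rank one, and defines a complete absolute
value on $K$ with $|e|<1$. Writing $K^\circ$ and $K^{\circ\circ}$ for the closed and the open unit disc, we have
$$
K^{\circ\circ}\subset\idm_V\subset V\subset K^\circ.
$$

\begin{lemma}
\label{completion}
Let $V$ be $\ell$-special and $0\neq e\in\idm_V$. There is a local homomorphism $V\ra\tilde{V}$ to an $e$-complete $\ell$-special
valuation ring with perfect field of fractions, having the following property.
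Suppose $A\ra V$ is a ring homomorphism, $e$ comes from $A$, and $B$ is an $A$-algebra such that $B[1/e]$ is \'etale over $A$.
Then every $A$-homomorphism $B\ra\tilde{V}$ lifts to an $A$-homomorphism $B\ra V$.
\end{lemma}

\proof
The ideal $\idi=\bigcap e^nV$ is prime, and $V_\idi=V[1/e]$. Put $V_0=V/\idi$ and $K_0=V_0[1/e]$.
Localizations and quotients of henselian valuation rings are henselian (\cite{Engler; Prestel 2005}, Corollary 4.1.4).
Hence $V_\idi$ is henselian, the absolute Galois group of its residue field $K_0$ is a quotient of that of $\Frac(V)$,
and $K_0$ is henselian for the absolute value given by $\sqrt{eV_0}$.
Let $V_1$ be the integral closure of $V_0$ in the perfect closure of $K_0$, let $\tilde{V}$ be its $e$-adic completion,
and set $K=\tilde{V}[1/e]$. This field is perfect. By Krasner's Lemma, $K_0$ is separably closed in $K$ and the two fields have the same absolute Galois group.
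The valuation ring $\tilde{V}$ is henselian, because it is $e$-complete and $\tilde{V}/e\tilde{V}=V_1/eV_1$ is henselian. So it is $\ell$-special.

Since $B\otimes_AK_0$ is \'etale over $K_0$, the image of $B\ra\tilde{V}$ lies in $K_0\cap\tilde{V}=V_0$.
By Hensel's Lemma, $B[1/e]\ra K_0$ lifts to $V_\idi$. The lift sends $B$ to the preimage of $V_0$ in $V_\idi$, which is $V$.
\qed

\medskip
We also need a standard form of the continuity of roots. Let $K$ be a field that is complete for a non-trivial non-archimedean absolute value,
and $T=K\langle X_1,\ldots,X_n\rangle$ the Tate algebra, with Gauss norm $\|\cdot\|$.

\begin{lemma}
\label{roots}
Let $\Phi,\Psi\in T^n$. Suppose that there are monic polynomials $H_i\in K^\circ[X_i]$ and elements $a_{ij}\in T$, for $1\leq i,j\leq n$, with
$$
H_i=\sum_j a_{ij}\Phi_j\quad\text{and}\quad \|a_{ij}(\Psi_j-\Phi_j)\|<1.
$$
Then $T/(\Phi)$ and $T/(\Psi)$ have the same finite dimension over $K$.
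\end{lemma}

\proof
Let $E$ be the quotient of $T\langle\tau\rangle$ by the $n$ elements $\Phi_j+\tau(\Psi_j-\Phi_j)$.
In $E$, each $H_i$ equals the class of an element of norm $<1$. Repeated division with remainder by the $H_i$ therefore
converges, and shows that $E$ is generated over $K\langle\tau\rangle$ by the finitely many products $X_1^{\alpha_1}\cdots X_n^{\alpha_n}$ with $\alpha_i<\deg(H_i)$.
The ring $K\langle\tau\rangle$ is a principal ideal domain, and the local rings of $T\langle\tau\rangle$ at maximal ideals are regular
of dimension $n+1$. At a maximal ideal of $E$ lying over the prime element $\pi\in K\langle\tau\rangle$, our $n$ elements together with $\pi$
form a system of parameters, hence a regular sequence. So $E$ is torsion-free, and thus free, over $K\langle\tau\rangle$.
Now compare the fibers at $\tau=0$ and $\tau=1$.
\qed

%===========================================================
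\section{\'Etale uniformizations}
\label{uniformizations}

Throughout this section, $X$ is a noetherian scheme, $Z\subset X$ a closed subscheme and $U$ its complement.
A \emph{chart} is a morphism of finite type $Y\ra X$ from an affine scheme that satisfies (U1) and (U2).
A \emph{test map} is a morphism $\Spec(V)\ra X$ as in (U3). Thus an \'etale uniformization of level $\ell$ is a chart through which
all test maps factor. It is then also one of level $1$, and when no level is mentioned we mean level $1$.
Since fields count as valuation rings, it is surjective over $U$.

\begin{proposition}
\label{necessary}
If $(X,Z)$ has an \'etale uniformization, then $U$ is regular, and for each $x\in X$ the scheme $\Spec(\hat{\OO}_{X,x})$ is regular over $U$.
\end{proposition}

\proof
Let $Y\ra X$ be the uniformization. The first assertion holds because $U$ has a regular \'etale covering.
Let $\idq$ be a prime of $C=\hat{\OO}_{X,x}$ lying over $U$. Choose a valuation ring $V$ of an algebraic closure of $\kappa(\idq)$
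that dominates $C/\idq$. By (U3) we get a $C$-morphism from $\Spec(V)$ to $Y'=Y\times_X\Spec(C)$.
It sends the closed point to the closed fiber of $Y'$. There $Y'$ has the same completed local rings as $Y$, so it is regular.
Hence $Y'$ is also regular at the image of the generic point. At this point $Y'$ is flat over $C_\idq$, so $C_\idq$ is regular.
\qed

\medskip
Existence can be checked one valuation at a time, by the usual compactness argument:

\begin{proposition}
\label{compact}
If every test map factors through some chart, then $(X,Z)$ has an \'etale uniformization of level $\ell$.
\end{proposition}

\proof
Finite disjoint unions and affine open subschemes of charts are charts. So we may assume that $X=\Spec(R)$ is affine, with $Z$ given by an ideal $\ida$.
Let $\mathscr{Y}$ be a set of representatives for the charts, and suppose that the assertion fails.
Then for each finite subset $\Sigma\subset\mathscr{Y}$ there is a test map $R\ra V_\Sigma$ that factors through no member of $\Sigma$.
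Choose an ultrafilter on the set of all $\Sigma$ that contains $\{\Sigma\mid Y\in\Sigma\}$ for every $Y\in\mathscr{Y}$, and let $V$ be the
ultraproduct of the $R$-algebras $V_\Sigma$.

Being $\ell$-special is a first-order property: apart from Hensel's Lemma, it says that there are no irreducible separable polynomials of certain degrees
over the field of fractions. So $V$ is $\ell$-special. Since $\ida$ is finitely generated, we have $\ida V\neq 0$. Hence $R\ra V$ is a test map, and
factors through some $Y\in\mathscr{Y}$. As $Y$ is given by finitely many equations over $R$, {\L}o\'s's Theorem shows that $Y$ has a
$V_\Sigma$-valued point for some $\Sigma$ containing $Y$, contradiction.
\qed

%===========================================================
\section{Dilatations and perturbed roots}
\label{construction}

We begin with the tube. Note that the ambient ring $\Lambda$ in the following statement may be arbitrarily singular at its closed point.

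\begin{proposition}
\label{tube}
Let $\Lambda$ be a local noetherian ring, $I\subset\Lambda$ a prime ideal of height $n$, and $e\in\idm_\Lambda\smallsetminus I$.
Suppose that $S=\Lambda/I$ is regular, and let $x_1,\ldots,x_d\in\Lambda$ represent a regular system of parameters.
Suppose that $G_1,\ldots,G_n\in I$ and $a\geq 1$ satisfy
$$
e^aI\subset (G_1,\ldots,G_n)+I^2.
$$
Put $k=2a+1$, and consider the subalgebra
$$
P=\Lambda[I/e^{a+1},\,G_1/e^k,\ldots,G_n/e^k]\subset\Lambda[1/e].
$$
Then $\idm_\Lambda$ and the adjoined fractions generate a maximal ideal of $P$. The corresponding local ring $Q$ has the same residue field as $S$,
and it is regular, with regular system of parameters
$$
x_1,\ldots,x_d,\;G_1/e^k,\ldots,G_n/e^k.
$$
If $f\in\Lambda$ is congruent to $e^j$ modulo $I$, for some $j\leq a$, then $f$ and $e^j$ differ by a unit in $Q$.
\end{proposition}

\proof
The map $\Lambda[1/e]\ra S[1/e]$ kills the adjoined fractions, so it induces a surjection $P\ra S$.
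The fractions generate its kernel $J$, because the ideal that they generate contains $IP$.
For $h\in I$ write $e^ah=\sum c_iG_i+\sum h'_jh''_j$ with $h'_j,h''_j\in I$. Dividing by $e^k$ gives
$$
\frac{h}{e^{a+1}}=\sum c_i\frac{G_i}{e^k}+e\sum\frac{h'_j}{e^{a+1}}\cdot\frac{h''_j}{e^{a+1}}.
$$
By the Nakayama Lemma, $JQ$ is generated by the $G_i/e^k$. So the displayed $d+n$ elements generate $\idm_Q$.
On the other hand $P[1/e]=\Lambda[1/e]$, whence $J$ has height $n$ and $\dim(Q)\geq n+d$. Thus $Q$ is regular.
The last assertion holds because $IQ\subset e^{a+1}Q$.
\qed

\medskip
The following is our key result. In its application, $e$ will cut out the bad locus, and the $g_i$ will be the branches of the boundary that pass through $\idp$.

\begin{theorem}
\label{key}
Let $A$ be a noetherian ring in which $\ell$ is invertible. Let $e\in A$ be such that $A/eA$ is quasi-excellent and $eA$ contains a prime number $p$.
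Let $A\ra V$ be a homomorphism to an $e$-complete $\ell$-special valuation ring with perfect field of fractions.
Write $\hat{A}$ for the $e$-adic completion, and $\idp$ for the kernel of $\hat{A}\ra V$.
Suppose that $\hat{A}_\idp$ is regular, that $g_1,\ldots,g_s\in A$ are part of a regular system of parameters of $\hat{A}_\idp$, and that $\delta\in A$ is non-zero in $V$.

Then there are a finitely generated $A$-algebra $B$ and an $A$-homomorphism $B\ra V$, with center $\idb\subset B$, such that
$B[1/e]$ is \'etale over $A$ and $e\delta g_1\cdots g_s$ is a monomial in $B_\idb$.
\end{theorem}

\proof
Write $K=V[1/e]$. Note that $p\neq\ell$, because $p\in\idm_V$. We proceed in five steps.

\medskip
\emph{Step 1: A regular ring and its equations.}
The ring $\hat{A}$ is quasi-excellent, by Theorem \ref{known} (i). Extend the given elements to a regular system of parameters
$g=(g_1,\ldots,g_c)$ of $\hat{A}_\idp$, with $g_i\in\idp$. Choose a multiple $\delta'\in\hat{A}\smallsetminus\idp$ of $\delta$ such that
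$g$ generates $\idp\hat{A}[1/\delta']$ and $(\hat{A}/\idp)[1/\delta']$ is regular.
Since $V$ is $e$-adically separated, $e^\alpha/\delta'\in V$ for some $\alpha\geq 0$.
Apply Theorem \ref{known} (iii) to the subring $D=(\hat{A}/\idp)[e^\alpha/\delta']$ of $V$. We obtain a regular subring $W\subset V$.
Let $S$ be its localization at the center of $V$, with dimension $d\geq 1$ and residue field $\kappa$. Choose a presentation
$$
W=\hat{A}[z]/I,\qquad z=(z_1,\ldots,z_m),\qquad m\geq d,
$$
and let $\Lambda$ be the localization of $\hat{A}[z]$ with $S=\Lambda/I\Lambda$.
The prime $I$ lies over $\idp$, with finite residue field extension, so it has height $m+c$.

We shall use twice that \emph{a finitely generated projective $S[1/e]$-module of rank at least $d$ is free}.
Indeed, it is the localization of a finite $S$-module, which has a finite free resolution. So it is stably free. Since $\dim S[1/e]<d$, it is
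free by Bass's Cancellation Theorem (\cite{Bass 1964}, Theorem 9.3).

Let $\bar{I}$ be the image of $I$ in $(\hat{A}/\idp)[z]$. After inverting $\delta'$, it defines a closed embedding of codimension $m$ between regular schemes.
As $\delta'$ is a unit in $S[1/e]$, the module $\bar{I}/\bar{I}^2\otimes_WS[1/e]$ is projective of rank $m$, hence free.
Choose $F=(F_1,\ldots,F_m)$ in $I$ representing a basis. Then $F$ and $g$ generate $I/I^2\otimes_WS[1/e]$. So for all large $a$ we have
\begin{equation}
\label{conormal}
e^aI\Lambda\subset (F,g)\Lambda+I^2\Lambda.
\end{equation}

Next choose polynomials $x=(x_1,\ldots,x_r)$ in $\hat{A}[z]$ as follows. The first $d$ represent a regular system of parameters of $S$ in which $e$ is a monomial.
The differentials of the others form a basis of $\Omega_{\kappa/\hat{A}}$. In particular, they are linearly independent in $\Omega_{\kappa/\FF_p}$, so
$x_{d+1},\ldots,x_r$ are $p$-independent in $\kappa$. By the Nakayama Lemma, $dx_1,\ldots,dx_r$ generate $\Omega_{S/\hat{A}}$.
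Since the $g_i$ do not involve $z$, it follows that the rows of the $(m+r)\times m$ matrix
$$
M=\partial(F,x)/\partial z
$$
generate $S[1/e]^m$. So $M$ defines a split injection $S[1/e]^m\ra S[1/e]^{m+r}$. Its cokernel is projective of rank $r\geq d$, hence free.
Clearing denominators, we find an $(m+r)\times r$ matrix $\beta$ over $\hat{A}[z]$ such that
$$
\Delta=\det(M\mid\beta)
$$
is a unit in $S[1/e]$. Fix $a\geq 1$ so large that \eqref{conormal} holds and $\Delta\delta$ divides $e^a$ in $S$. Put $k=2a+1$.

Now apply Proposition \ref{tube} with $G=(F,g)$. This yields a regular local ring $Q$ of dimension $d+m+c$, with regular system of parameters
$$
x_1,\ldots,x_d,\quad F_1/e^k,\ldots,F_m/e^k,\quad g_1/e^k,\ldots,g_c/e^k.
$$
By the last assertion of that proposition, $e$ is a monomial in $x_1,\ldots,x_d$ in $Q$, and $\Delta\delta$ divides $e^a$ in $Q$.

\medskip
\emph{Step 2: The perturbed equations define a regular ring.}
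Let $N\geq k+2$ be an integer, to be fixed in Step 5, and put $q=p^{2N}$. Then $q\in e^{2N}A$.
Introduce variables $v=(v_1,\ldots,v_r)$, and write $v^q=(v_1^q,\ldots,v_r^q)$. Choose a column $\Psi$ of $m+r$ polynomials from $A[z,v]$ with
\begin{equation}
\label{perturbed}
\Psi=\begin{pmatrix}\Psi'\\ \Psi''\end{pmatrix}\equiv\begin{pmatrix}F\\ x-v^q\end{pmatrix}+e^N\beta v\quad\text{modulo } e^{2N}\hat{A}[z,v].
\end{equation}
The entries of $\Psi'/e^k$ lie in $Q[v]$, and are congruent to those of $F/e^k$ modulo $e^2$.
By $p$-independence, $\kappa[v_{d+1},\ldots,v_r]/(v_j^q-x_j\mid j>d)$ is a field. So
$$
\idM=(\idm_Q,\;v_1,\ldots,v_d,\;v_{d+1}^q-x_{d+1},\ldots,v_r^q-x_r)
$$
is a maximal ideal of $Q[v]$. It has height $d+m+c+r$, and it is the only prime containing $\idm_Q$, $\Psi'/e^k$ and $\Psi''$. Consider the local ring
$$
C=Q[v]_\idM/(\Psi'/e^k,\Psi'').
$$
We have imposed $m+r$ equations, so $\dim(C)\geq d+c$.
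In $C$, the elements $F_i/e^k$ and $v_j^q-x_j$ are divisible by $e^2$, so they lie in $\idm_C^2$. It follows that also $x_1,\ldots,x_d\in\idm_C^2$.
Thus $\idm_C$ is generated by the $d+c$ elements
\begin{equation}
\label{parameters}
v_1,\ldots,v_d,\quad g_1/e^k,\ldots,g_c/e^k,
\end{equation}
and $C$ is regular.

If the parameter $x_j$, $j\leq d$ occurs in the monomial $e$, then $v_j^q-x_j\in e^2C\subset x_j\idm_C$. So $x_j$ and $v_j^q$ differ by a unit in $C$.
Hence $e$ is a monomial in $v_1,\ldots,v_d$. The same holds for $\delta$, which divides $e^a$. Since $g_i=e^k\cdot g_i/e^k$, we conclude that
$e\delta g_1\cdots g_s$ is a monomial in $v_1,\ldots,v_d,g_1/e^k,\ldots,g_s/e^k$.

\medskip
\emph{Step 3: The Jacobian.}
Let $\Theta\in A[z,v]$ be the determinant of $\partial\Psi/\partial(z,v)$. Since $q\in e^{2N}A$, differentiating \eqref{perturbed} gives
$$
\partial\Psi/\partial z\equiv M\ \text{ modulo } e^N,\qquad \partial\Psi/\partial v\equiv e^N\beta\ \text{ modulo } e^{2N}.
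$$
Therefore $\Theta=e^{Nr}(\Delta+e^Nw)$ for some $w\in\hat{A}[z,v]$. In $C$ the element $\Delta$ divides $e^a$, and $N>a$.
So $\Theta$ and $e^{Nr}\Delta$ differ by a unit in $C$. In particular, \emph{$\Theta$ divides a power of $e$ in $C$}.

\medskip
\emph{Step 4: Descent from $\hat{A}$ to $A$.}
Let $h_1,\ldots,h_t$ generate $I$. Choose $h_j^*,F_i^*,g_i^*\in A[z]$ that are congruent to $h_j,F_i,g_i$ modulo $e^k\hat{A}[z]$, with $g_i^*=g_i$ for $i\leq s$. Put
$$
P^*=A[z][h_j^*/e^{a+1},\,F_i^*/e^k,\,g_i^*/e^k]\subset A[z][1/e].
$$
Since $A\ra\hat{A}$ is flat, $P^*\otimes_A\hat{A}$ is the $\hat{A}[z]$-subalgebra of $\hat{A}[z][1/e]$ with the same generators.
This subalgebra does not change if we remove the asterisks. So $Q$ is one of its local rings.
As $A/e^kA=\hat{A}/e^k\hat{A}$, we have $\Psi'\equiv F^*$ modulo $e^kA[z,v]$. Thus we may form the finitely generated $A$-algebra
$$
B^*=P^*[v]/(\Psi'/e^k,\Psi''),
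$$
and $C$ is a local ring of $B^*\otimes_A\hat{A}$ at a prime containing $e$. Let $\idb\subset B^*$ be the preimage of $\idm_C$.
Lemma \ref{descent} applies to $B^*_\idb\ra C$. So $B^*_\idb$ is regular, and has the same cotangent space as $C$.
The elements $v_1,\ldots,v_d,g_1/e^k,\ldots,g_s/e^k$ belong to $B^*$, and by \eqref{parameters} they are part of a regular system of parameters.
The divisibilities from Steps 2 and 3 descend. So $e\delta g_1\cdots g_s$ is a monomial in $B^*_\idb$, and $\Theta$ divides a power of $e$ there.

Invert an element of $B^*\smallsetminus\idb$, such that $\Theta$ divides a power of $e$ in the resulting ring $B$.
Then $B[1/e]$ arises from $A[z,v]/(\Psi)$ by inverting one element, and $\Theta$ is a unit in it. Hence $B[1/e]$ is \'etale over $A$.

\medskip
\emph{Step 5: Lifting the valuation.}
It remains to construct a local $\hat{A}$-homomorphism $C\ra V$, for $N$ sufficiently large.
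Let $z^0\in V^m$ be the image of $z$ under $W\subset V$, and set $x^0=x(z^0)\in V^r$.
The rational point $z^0\in\Spec K[z]$ lies over the prime $I\subset\hat{A}[z]$, and $(F,g)$ generates $I\hat{A}[z]_I$, by \eqref{conormal}.
Since $g$ vanishes in $K$, the polynomials $F$ generate $IK[z]$ near $z^0$. So the local ring of $K[z]/(F)$ at $z^0$ is a local factor of
$\Frac(W)\otimes_{\kappa(\idp)}K$ with residue field $K$. Its dimension $\mu$ over $K$ is the inseparable degree of $\kappa(\idp)\subset\Frac(W)$.
In particular, $\mu$ is a power of $p$, possibly $\mu=1$.

Choose $\nu\geq 1$ and $u\in K[z]$ with $u(z^0)=1$, such that all $uh_j$ and all $u\cdot(z_i-z_i^0)^\nu$ lie in $(F)K[z]$.
Substitute
$$
z=z^0+e^\sigma\zeta,\qquad\zeta=(\zeta_1,\ldots,\zeta_m),
$$
where $\sigma\geq 1$ is so large that $u$ becomes a unit in $K\langle\zeta\rangle$.
Then $K\langle\zeta\rangle/(F)$ has dimension $\mu$. Moreover, there is a constant $\rho\geq 1$ such that all $h_j$ and all $\zeta_i^\nu$ are linear combinations
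of $F_1,\ldots,F_m$ with coefficients in $K\langle\zeta\rangle$ of norm at most $\rho$. None of these choices involves $N$. We now fix $N\geq k+2$ with
$$
\rho\,|e|^N<|e|^k.
$$

Under our substitution, polynomials from $\hat{A}[z,v]$ have norm at most $1$ in $K\langle\zeta,v\rangle$. So \eqref{perturbed} gives
$$
\|\Psi'_i-F_i\|\leq|e|^N\quad\text{and}\quad\|\Psi''_j-(x_j^0-v_j^q)\|\leq|e|.
$$
Thus Lemma \ref{roots} applies to $\Phi=(F,x^0-v^q)$ and $\Psi$, with the monic polynomials $\zeta_i^\nu$ and $v_j^q-x_j^0$. We get
$$
\dim_K K\langle\zeta,v\rangle/(\Psi)=\dim_K K\langle\zeta,v\rangle/(\Phi)=\mu q^r.
$$
This is a power of $p$, whereas every finite extension of $K$ has degree a power of $\ell$.
Hence some residue field of this algebra equals $K$. In other words, $\Psi$ has a zero $(\zeta^1,v^1)$ with coordinates in $K^\circ$.

The point $z^1=z^0+e^\sigma\zeta^1$ is congruent to $z^0$ modulo $K^{\circ\circ}\subset\idm_V$. So it lies in $V^m$, and
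$z\mapsto z^1$ defines a local homomorphism $\Lambda\ra V$. It kills $g$, and the equations $\Psi'=0$ yield
$$
|F_i(z^1)|\leq|e|^N<|e|^k,\qquad |h_j(z^1)|\leq\rho\,|e|^N<|e|^k.
$$
So all fractions adjoined in Proposition \ref{tube} map to $K^{\circ\circ}$, and we obtain a local homomorphism $Q\ra V$.
The equations $\Psi''=0$ show that $(v_j^1)^q\in x_j^0+K^{\circ\circ}\subset V$, whence $v_j^1\in V$.
The resulting map $Q[v]\ra V$ kills $\Psi'/e^k$ and $\Psi''$. The preimage of $\idm_V$ is a prime containing these elements and $\idm_Q$, so it equals $\idM$.
This gives the desired local homomorphism $C\ra V$.
\qed

%===========================================================
\section{Existence of \'etale uniformizations}
\label{existence}

\begin{theorem}
\label{main}
Let $X$ be a noetherian scheme on which $\ell$ is invertible, and $Z\subset X$ a quasi-excellent closed subscheme whose complement $U$ is regular.
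Then the following are equivalent:
\begin{enumerate}[\rm (i)]
\item For each $z\in Z$, the scheme $\Spec(\hat{\OO}_{X,z})$ is regular over $U$.
\item The pair $(X,Z)$ has an \'etale uniformization of level $\ell$.
\end{enumerate}
Both conditions hold if $X$ is quasi-excellent.
\end{theorem}

\proof
The implication (ii) $\Rightarrow$ (i) is Proposition \ref{necessary}. If $X$ is quasi-excellent, the maps $\OO_{X,z}\ra\hat{\OO}_{X,z}$ are regular, so (i) holds.

Now assume (i). By Proposition \ref{compact}, it suffices to factor a given test map $\Spec(V)\ra X$ through a chart.
We may assume that $X=\Spec(R)$, with $Z$ given by an ideal $\ida$. Let $R'$ be the $\ida$-adic completion. Then:
\begin{equation}
\tag{$*$}
\parbox{0.85\textwidth}{$R'$ is a flat quasi-excellent $R$-algebra with $R/\ida^n=R'/\ida^nR'$ for all $n$, and both $\Spec(R)$ and $\Spec(R')$ are regular outside the zero set of $\ida$.}
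\end{equation}
Indeed, $R'$ is quasi-excellent by Theorem \ref{known} (i). Its completions at maximal ideals are among the rings $\hat{\OO}_{X,z}$, so the regularity follows from (i) by faithful flatness.
From now on we use only $(*)$.

Suppose that $\idc\subset R$ is an ideal containing a power of $\ida$. Then $\idc V$ is non-zero, and is generated by some $w\in\idc$.
So $R\ra V$ factors over the affine blow-up algebra $R_1=R[\idc/w]$. The morphism $\Spec(R_1)\ra\Spec(R)$ is an open embedding over $U$, hence charts over $R_1$ are charts over $R$.
Moreover, $(*)$ holds for $R_1$, $\ida R_1$ and $R_1\otimes_RR'$. We are thus free to replace $R$ by $R_1$. Taking $\idc=R$, we may in particular invert elements that become units in $V$.

Taking $\idc=\ida$, we may assume that $\ida=fR$ is principal. Next, apply Theorem \ref{known} (ii) to $R'\otimes\QQ$ and the zero set of $f$.
The ideal to be blown up contains a power of $f$. By $(*)$, it is extended from an ideal $\idc\subset R$ containing a power of $f$.
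After the corresponding replacement, $f$ is a monomial in all local rings of $R'\otimes\QQ$.

Let $T\subset\Spec(R)$ be the set of primes at which $f$ is not a monomial. It is contained in the zero set of $f$, and it is closed by Lemma \ref{open}.
Lemma \ref{descent} and $(*)$ show that its preimage in $\Spec(R')$ is the analogous set for $R'$. So $T$ has no point of characteristic zero, and
the radical ideal $\idt\subset R$ of $T$ contains a positive integer.
If the center of $V$ lies outside $T$, then a small affine neighborhood of it is the desired chart.
Otherwise, $V$ has residue characteristic $p>0$. After inverting an integer prime to $p$, we have $p\in\idt$.

Choose a generator $e\in\idt$ of $\idt V$, and put $A=R[\idt/e]$. Then $e$ is a non-zero non-unit in $V$, the ideal $eA$ contains $p$ and $f$,
and $A/eA$ is quasi-excellent. By $(*)$, the $e$-adic completion $\hat{A}$ is also the $e$-adic completion of the quasi-excellent ring $A\otimes_RR'$.
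Since $A[1/e]=R[1/e]$, it follows that the map $R'\ra\hat{A}[1/e]$ is regular.

Let $V\ra\tilde{V}$ be as in Lemma \ref{completion}, let $\idp$ be the kernel of $\hat{A}\ra\tilde{V}$, and let $\idp'\subset R'$ and $\idp_0\subset R$ be its preimages.
These primes do not contain $e$, so $\idp_0\notin T$. Hence $f$ is a monomial in $R_{\idp_0}$ and in $R'_{\idp'}$, and $\hat{A}_\idp$ is regular.
If $f\notin\idp_0$, set $s=0$. If $f\in\idp_0$, let $g_1,\ldots,g_s\in R$ represent the parameters of $R_{\idp_0}$ that divide $f$.
They are part of a regular system of parameters of $R'_{\idp'}$, by Lemma \ref{descent}, and hence of $\hat{A}_\idp$.
In both cases there is some $\delta\in R\smallsetminus\idp_0$ such that $f$ divides a power of $\delta g_1\cdots g_s$ in $R$.

Now Theorem \ref{key} gives a finitely generated $A$-algebra $B$ and a homomorphism $B\ra\tilde{V}$ with center $\idb$, such that $B[1/e]$ is \'etale over $A$
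and $f$ is a monomial in $B_\idb$. Since $e$ divides $f$, the ring $B[1/f]$ is \'etale over $R[1/f]$, and in particular regular.
By Lemma \ref{open}, we may shrink $\Spec(B)$ around $\idb$ so that it becomes a chart.
Finally, Lemma \ref{completion} lifts $B\ra\tilde{V}$ to an $A$-homomorphism $B\ra V$.
\qed

\medskip
For a single valuation, we obtain a separable form of local uniformization:

\begin{corollary}
Let $R$ be a quasi-excellent domain, and $0\neq f\in R$ such that $R[1/f]$ is regular. Let $V$ be a valuation ring of the separable closure of $\Frac(R)$ that contains $R$.
Then there is a finitely generated regular $R$-subalgebra $B\subset V$ such that $f$ cuts out a divisor with strict normal crossings, as a set, and $B[1/f]$ is \'etale over $R$.
\end{corollary}

\proof
Let $\Spec(B)$ be a connected component of an \'etale uniformization to which $V$ lifts. By (U2), its generic point is the only point over the generic point of $\Spec(R)$.
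So $B\ra V$ is injective.
\qed

\medskip
The next statement has two global consequences. The gluing in the second is the one familiar from bug-eyed covers \cite{Kollar 1992}.

\begin{corollary}
Let $X$ be a quasi-excellent noetherian scheme, $U\subset X$ a dense regular open set with complement $Z$, and $Y\ra X$ an \'etale uniformization.
\begin{enumerate}[\rm (i)]
\item There is a blowing-up $X'\ra X$ with center supported on $Z$ such that the strict transform $Y'\ra X'$ is faithfully flat. In particular, $Y\ra X$ is an $h$-covering.
\item There is a regular algebraic space $\tilde{X}$, of finite type over $X$ but not necessarily separated, such that $\tilde{X}\ra X$ is an isomorphism over $U$,
the preimage of $Z$ has normal crossings, and {\rm (U3)} holds.
\end{enumerate}
\end{corollary}

\proof
(i) Since $Y\ra X$ is flat over $U$, there is such a blowing-up with $Y'\ra X'$ flat (\cite{Raynaud; Gruson 1971}, Part I, Th\'eor\`eme 5.2.2).
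Each point of $X'$ is the center of a valuation ring with algebraically closed field of fractions whose generic point maps to $U$.
It lifts to $Y\times_XX'$ by (U3), and the lift factors through $Y'$. So $Y'\ra X'$ is surjective.

(ii) The morphism $Y_U\ra U$ is \'etale, separated and surjective. Hence the complement $E$ of the diagonal in $Y_U\times_UY_U$ is open and closed.
The disjoint union of $E$ and the diagonal copy of $Y$ is an \'etale equivalence relation on $Y$ over $X$. Let $\tilde{X}$ be the quotient.
Then $Y\ra\tilde{X}$ is an \'etale covering and $\tilde{X}_U=U$, and the assertions follow.
\qed

\medskip
Here is the extension of Hartl's theorem. It applies to regular rigid spaces over discretely valued fields that fail to be smooth,
and to analytic adic spaces of mixed characteristic that lie over no field at all. In this generality, semistability is replaced by strict normal crossings.

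\begin{corollary}
Let $A$ be a noetherian ring that is complete with respect to some $e\in A$. Suppose that $A/eA$ is quasi-excellent and $A[1/e]$ is regular.
Then there is an $e$-adically complete regular $A$-algebra $\hat{B}$, topologically of finite type, in which $e$ cuts out a divisor with strict normal crossings, as a set, such that
$$
\Spa(\hat{B}[1/e],\hat{B})\longrightarrow\Spa(A[1/e],A^+)
$$
is an \'etale covering. Here $A^+$ denotes the integral closure of $A$ in $A[1/e]$.
\end{corollary}

\proof
The ring $A$ is quasi-excellent, by Theorem \ref{known} (i). Let $\Spec(B)$ be an \'etale uniformization for the zero set of $e$, and $\hat{B}$ the $e$-adic completion.
By Lemma \ref{descent}, $e$ is a monomial at all maximal ideals of $\hat{B}$, hence at all primes.
The source of the displayed morphism is open in the analytification of the \'etale $A[1/e]$-scheme $\Spec(B[1/e])$, so the morphism is \'etale.
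Each point of the target comes from a homomorphism $A\ra V$ to an $e$-complete valuation ring with algebraically closed field of fractions.
It extends to $B$ by (U3), and then to $\hat{B}$.
\qed

\medskip
With \'etale uniformizations in place of resolutions, Grothendieck's criterion becomes an equivalence. The argument for sufficiency is his (\cite{EGA IVb}, Proposition 7.9.5).

\begin{corollary}
A noetherian ring $R$ is quasi-excellent if and only if for each domain $A$ that is a finite $R$-algebra, there is a closed subset $Z\subsetneqq\Spec(A)$ such that $(\Spec(A),Z)$ has an \'etale uniformization.
\end{corollary}

\proof
If $R$ is quasi-excellent, take the singular locus for $Z$ and apply Theorem \ref{main}.
Conversely, Proposition \ref{necessary} shows that each $\Spec(A)$ contains a dense regular open set. So all finitely generated $R$-algebras have open regular locus (\cite{EGA IVb}, Theorem 6.12.4).
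The same proposition shows that the local rings of $A$ have regular generic formal fibers.
Given primes $\idp\subset\idq$ of $R$ and a finite extension $\kappa(\idp)\subset L$, choose a finite $R/\idp$-algebra $A\subset L$ with $\Frac(A)=L$.
Then $\widehat{R_\idq}\otimes_RL$ is the product of the generic formal fibers of $A$ at the primes over $\idq$, so it is regular. Thus the formal fibers of $R$ are geometrically regular.
\qed

%===========================================================
\section{Local rings}
\label{local rings}

The spectrum of a field is quasi-excellent. So for isolated singularities, Theorem \ref{main} holds with no excellence hypothesis:

\begin{theorem}
\label{isolated}
Let $R$ be a local noetherian ring in which $\ell$ is invertible. Then $(\Spec(R),\{\idm_R\})$ has an \'etale uniformization of level $\ell$ if and only if
the punctured spectrum of the formal completion $\hat{R}$ is regular.
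\end{theorem}

\proof
The condition is necessary by Proposition \ref{necessary}. If it holds, then the punctured spectrum of $R$ is regular, by faithful flatness, and Theorem \ref{main} applies.
\qed

\medskip
It would not suffice to assume that the punctured spectrum of $R$ itself is regular. Counterexamples occur already in dimension one, for instance
inside the $p$-radical closure. Recall from \cite{Schroeer 2020} that for a local noetherian $\FF_p$-algebra $R$ with integral completion,
this is the ring $R^\prc$ of all elements of $\hat{R}$ that have some $p^\nu$-th power in $R$.
For isolated singularities, we can say exactly which of its intermediate rings can be uniformized:

\begin{corollary}
Let $R$ be a local noetherian $\FF_p$-algebra of positive dimension, such that $\hat{R}$ is integral with regular punctured spectrum.
For a noetherian intermediate ring $R\subset B\subset R^\prc$, the following are equivalent:
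\begin{enumerate}[\rm (i)]
\item The generic formal fiber of $B$ is reduced.
\item The pair $(\Spec(B),\{\idm_B\})$ has an \'etale uniformization.
\item The pair $(\Spec(B),Z)$ has an \'etale uniformization for some closed subset $Z\neq\Spec(B)$.
\end{enumerate}
These conditions fail if $B\neq R$ is a finite $R$-algebra.
\end{corollary}

\proof
If (i) holds, then $\hat{B}=\hat{R}$ by \cite{Schroeer 2020}, Theorem 3.7, so (ii) follows from Theorem \ref{isolated}.
The implication (ii) $\Rightarrow$ (iii) is trivial, and (iii) $\Rightarrow$ (i) follows from Proposition \ref{necessary}.
If $B\neq R$ is finite, its generic formal fiber is non-reduced by \cite{Schroeer 2020}, Corollary 3.3.
\qed

\medskip
The charts constructed in Section \ref{construction} depend on the valuation, and they are glued only over the regular locus.
Is there a way to glue them along the boundary as well, so as to obtain a regular algebraic space or stack that is universally closed over $X$?

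%===========================================================
\end{document}
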